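\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cH{\mathcal H}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\ve{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Two-parameter families with real multiplication]{Two-parameter families of hyperelliptic jacobians with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of degree $g\geq 9$ with no subfields other than $\Q$ and $F$. If complex hyperelliptic curves of genus $g$ with real multiplication by $F$ vary with two moduli, then $p=2g+1$ is prime, $F=\Q(\cos 2\pi/p)$, and the curves are those constructed by Mestre. This determines all families with more than one modulus in every prime genus $g\geq 11$.
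\end{abstract}

\maketitle

\section{Statement of Results}

Let $\cH_g$ be the moduli space of smooth complex hyperelliptic curves of genus $g$, and let $F$ be a totally real field of degree $g$. A curve $C$ of genus $g$ has \emph{real multiplication by $F$} if $F$ embeds in $\End^0(J(C))=\End(J(C))\otimes\Q$ with image fixed pointwise by the Rosati involution. We call $F$ \emph{primitive} if its only subfields are $\Q$ and $F$. Every field of prime degree is primitive, and so is every field with Galois group $S_g$ or $A_g$.

Let $p=2g+1$ be prime. An isogeny of degree $p$ between elliptic curves induces a rational function $u$ on their $x$-coordinates. Mestre \cite{Mes} showed that the curves
$$
y^2=u(x)-T
$$
have genus $g$ and real multiplication by $\Q(\cos 2\pi/p)$. As the isogeny and $T$ vary, they fill out an irreducible surface in $\cH_g$, whose closure we denote by $M_p$. For $p=5$ one gets the curves with multiplication by $\Q(\sqrt5)$. Elkin \cite{Elk} studied these by Zarhin's method \cite{Zar}, which reads the endomorphism ring off the Galois action on the Weierstrass points. Further constructions in large genus are due to Tautz, Top and Verberkmoes \cite{TTV} and to Ellenberg \cite{Ell}. All of them come from group actions, and all give abelian fields.

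It is natural to ask which other fields occur in families. For $g=2$ and $g=3$ a dimension count predicts a surface for every $F$, whereas for $g\geq5$ the expected dimension is negative. De Jong and Zhang \cite{dJZ} and Bainbridge and M\"oller \cite{BM} proved that for $g\geq4$ a whole Hilbert modular variety is never generically contained in the Torelli locus. The results of Baldi, Klingler and Ullmo \cite{BKU} constrain unexpected intersections in each fixed genus, but do not identify them. We prove a converse to Mestre's construction.

\begin{thm}[The Main Theorem]\label{main}
Let $F$ be a primitive totally real field of degree $g\geq9$. Let $S\subset\cH_g$ be an irreducible closed subvariety of dimension at least $2$ whose geometric generic member has real multiplication by $F$. Then
\begin{enumerate}
\item[(i)] $p=2g+1$ is prime and $F\cong\Q(\cos 2\pi/p)$;
\item[(ii)] $S=M_p$.
\end{enumerate}
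\end{thm}

\begin{cor}
Let $g\geq11$ be prime. If $2g+1$ is prime, Mestre's is the only family of hyperelliptic curves of genus $g$ with real multiplication and more than one modulus. If $2g+1$ is composite, there is no such family.
\end{cor}

\begin{cor}
If $g\geq9$ and $F$ has Galois group $S_g$ or $A_g$, then every family of hyperelliptic curves with real multiplication by $F$ has at most one modulus.
\end{cor}

\begin{rmk}
We do not treat fields with proper subfields, the genera $4\leq g\leq8$, or families with one modulus.
\end{rmk}

It suffices to prove the theorem for surfaces, since a larger $S$ would contain infinitely many surfaces satisfying the hypothesis. So assume $\dim S=2$. Choose a normal projective surface $\bar S$, finite over the closure of $S$ in the moduli space of stable curves, which carries a family of stable curves $C_s$ with $2g+2$ Weierstrass sections and with $F$ acting on the generic jacobian. Let $S^\circ\subset \bar S$ be the open set where $C_s$ is of compact type. A \emph{boundary curve} is an irreducible closed curve $Z\subset S^\circ$ over which $C_s$ is singular. This notation is kept throughout.

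For $s\in S^\circ$, the field $F$ splits the tangent space of $J(C_s)$ into orthogonal lines, spanned by unit vectors $v_1,\dots,v_g$. A node cuts $C_s$ into two \emph{sides}. For a side $Y$ of genus $h$, let $m_i(Y)$ be the squared length of the projection of $v_i$ to the tangent space of $J(Y)$. These numbers are locally constant along a boundary curve, and their sum is $h$. We call the node \emph{balanced} if $m_i(Y)=h/g$ for all $i$.

The Main Theorem rests on three statements, proved in Sections \ref{sumsec}, \ref{highsec} and \ref{chainsec} respectively.

\begin{thm}\label{sumthm}
There is a boundary curve whose general member has an unbalanced node.
\end{thm}

\begin{thm}\label{highthm}
If the general member of a boundary curve has a component of genus at least $2$, then all its nodes are balanced.
\end{thm}

\begin{thm}\label{chainthm}
Suppose that all components of the general member of a boundary curve are elliptic. Then they form a chain $E_1,\dots,E_g$. There are unit vectors $f_a$ tangent to $E_a$, and an element $\nu\in F$ whose matrix in the basis $(f_a)$ is symmetric and tridiagonal, with the following properties.
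\begin{enumerate}
\item[(i)] $\nu_{aa}=0$ for $1<a<g$, and $\nu_{a,a+1}=1$ for $1<a<g-1$.
\item[(ii)] Each of the two \emph{ends} $(\nu_{12},\nu_{11})$ and $(\nu_{g-1,g},\nu_{gg})$ is one of
$$(1,0),\quad(1,1),\quad(1,-1),\quad(\sqrt2,0).$$
\item[(iii)] Apart from ends of type $(\sqrt2,0)$, the $f_a$ identify all the $E_a$ with one curve $\C/\Lambda$. The two nodes of $E_a$, for $1<a<g$, differ by a point of order $2$ that is independent of $a$.
\end{enumerate}
\end{thm}

Section \ref{mainsec} deduces the Main Theorem, Section \ref{persec} collects facts about periods, and Section \ref{mestre} describes the boundary of $M_p$. Studying real multiplication through degenerations goes back to \cite{dJZ,BM}. The first-order description of $\cH_g$ near products of elliptic curves, and its derivation from theta constants, are in \cite{SB,GSM}. We need that expansion to order seven.

\section{Proof of the Main Result}\label{mainsec}

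By Theorems \ref{sumthm} and \ref{highthm}, some boundary curve has only elliptic components. Let $C_0$ be a general member of it, and let $\nu$ be as in Theorem \ref{chainthm}. Since $F$ is primitive, each of its irrational elements generates it and has $g$ distinct eigenvalues.

If both ends are among $(1,1)$ and $(\sqrt2,0)$, then $2$ is an eigenvalue of $\nu$. If both are among $(1,-1)$ and $(\sqrt2,0)$, then $-2$ is an eigenvalue. If $\nu_{11}=\nu_{gg}=0$, or if the ends are $(1,1)$ and $(1,-1)$, then $\nu$ is conjugate to $-\nu$, so the non-scalar element $\nu^2$ has a repeated eigenvalue. All of these are impossible.

Hence, after reversing the chain and changing the signs of $\nu$ and of some $f_a$, the ends are $(1,0)$ and $(1,-1)$. Put $p=2g+1$. The vectors $(\sin 2\pi ja/p)_a$, for $1\leq j\leq g$, are eigenvectors with eigenvalues $2\cos 2\pi j/p$. These numbers are Galois conjugate, so $p$ is prime. This proves (i).

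By Theorem \ref{chainthm}(iii) and Section \ref{mestre}, the pair $(C_0,\nu)$ also occurs in the boundary of $M_p$. The deformation space of $C_0$ as a hyperelliptic curve is smooth of dimension $2g-1$. By Lemma \ref{rank}(a) below, the period map identifies its tangent space with the symmetric tridiagonal matrices. Those that commute with $\nu$ are polynomials in $\nu$, hence are spanned by $1$ and $\nu$. So the locus to which $\nu$ extends has a $2$-dimensional tangent space, and contains at most one germ of a surface. Therefore $S=M_p$. \qed

\section{Period Matrices Near the Boundary}\label{persec}

On a stable hyperelliptic curve of compact type, the involution fixes every node and acts there by $(z,z')\mapsto(-z,-z')$. Thus all components have positive genus and are joined at Weierstrass points. In particular only finitely many such curves have a given polarized jacobian.

If $s\notin S^\circ$, then $F$ acts on the rational character group of the toric part of $J(C_s)$, so the toric rank is $g$. Hence $\bar S\setminus S^\circ$ maps to a single point of the Satake compactification of $\cA_g$, and $S^\circ\to\cA_g$ is finite.

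\subsection*{Plumbing}
Fix $s_0\in S^\circ$, with fibre $C_0$. Let $W$ be the dual of the space of regular forms on $C_0$, with its Hodge metric. For $s$ near $s_0$, each regular form $\omega$ on $C_0$ has a unique continuation $\omega(s)$, regular on $C_s$, with class in $\omega+H^{0,1}(C_0)$. The $H^{0,1}$-components define the period matrix $y(s)\in\Sym^2W$, with $y(s_0)=0$. Real multiplication gives
$$
y(s)\in\cF:=\bigoplus_i\C\, v_i\otimes v_i .
$$

Let $q$ be a node of $C_0$, with sides $Y,Y'$ and local equation $zz'=t$ in the family. Write $W=W_Y\oplus W_{Y'}$, and let $P_q$ be the projection to $W_Y$. For a symmetric tensor $x$, let $x^q$ be its component in $W_Y\otimes W_{Y'}$. Cutting the neck of $C_s$ and filling in a disc gives a deformation $Y'(s)$ of $Y'$.

We use the classical plumbing expansions \cite{Fay,Yam,HN}, in which the involution kills the even terms. If $\omega$ vanishes on $Y'$, then on $Y'(s)$ we have
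\begin{equation}\label{pl1}
\omega(s)=-\sum_{j\text{ odd}}t^j a_j(\omega)B_j .
\end{equation}
Here $a_j(\omega)$ is the coefficient of $z^{j-1}dz$ in $\omega(s)$, and $B_j$ is the form with principal part $z'^{-j-1}dz'$ and class in $H^{0,1}(Y')$. The bilinear relations then give, with a constant $\gamma\neq0$,
\begin{equation}\label{pl2}
y^q=\gamma\sum_{j\text{ odd}}\frac{t^j}{j}\,a_j\otimes a_j' .
\end{equation}
The vectors $a_j\in W_Y$ and $a_j'\in W_{Y'}$ are holomorphic in $s$. Where $t=0$, they are the Taylor coefficients of forms at the two branches of the node. The period matrix of $Y'(s)$ differs from the corresponding block of $y$ by $O(t^2)$.

At points $s$ with $t=0$ we write $u_q(s)=a_1$ and $u_q'(s)=a_1'$, and call these the \emph{evaluation vectors}. They are nonzero, and each is supported on the component that contains the corresponding branch. We omit $s$ when $s=s_0$.

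\begin{lemma}\label{rank}
\textup{(a)} We have $y^q=\gamma t\,(u_q\otimes u_q'+o(1))$. In particular, $q$ persists in $C_s$ if and only if $y^q(s)=0$.

\textup{(b)} If both components through $q$ have genus at least $2$, then $y^q(s)$ has rank at least $2$ for $s$ near $s_0$ with $t\ne0$.
\end{lemma}
\begin{proof}
Both follow from \eqref{pl2}. For (b), note that $a_1$ and $a_3$ are independent at a Weierstrass point of a curve of genus at least $2$.
\end{proof}

\subsection*{Boundary curves}
Let $Z$ be a branch of a boundary curve through $s_0$. A \emph{$Z$-node} is a node of $C_0$ that persists along $Z$. The \emph{$Z$-components} are the connected curves obtained by separating $C_0$ at the $Z$-nodes.

\begin{lemma}\label{diag}
The $v_i$ can be chosen so that $y=\tau\sum v_i\otimes v_i$ along $Z$, with $\tau$ non-constant. For every $Z$-node $q$, the matrix of $P_q$ in the basis $(v_i)$ is then real, and it commutes with no non-scalar diagonal matrix. The $\Q$-algebra $D_Z\subset\End^0(J(C_0))$ generated by $F$ and $P_q$ satisfies $D_Z\otimes\R=\Mat_g(\R)$.
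\end{lemma}
\begin{proof}
Put $P=P_q$. The elements of $F$ commuting with $P$ form a subfield. It is not $F$, for then $P$ would be a nontrivial idempotent in $F$. So it is $\Q$, and the graph joining $i$ to $j$ when $P_{ij}\neq0$ is connected.

Write $y=\sum y_i\,v_i\otimes v_i$. The condition $y^q=0$ reads $P_{ij}y_j=y_i\bar P_{ij}$. Hence the ratios $y_i/y_j$ are constants of modulus $1$ along $Z$, and we can make them equal to $1$. The same condition then says that $P_q$ is real for every $Z$-node $q$. The assertion on $D_Z$ follows from connectedness.
\end{proof}

With this choice we identify $\cF$ with the matrix algebra $F\otimes\C$, and we use real orthonormal bases adapted to the $Z$-components. Then $y=\tau I$ on $Z$, and
\begin{equation}\label{scalar}
x\in\cF\text{ and }x^q=0\text{ for one $Z$-node }q\quad\Longrightarrow\quad x\text{ is scalar}.
\end{equation}

Let $z\in Z$, and take an arc through $z$ along which $C_s$ is generically smooth. Let $\nu(z)\in\cF$ be the leading coefficient of $y-(\tr y/g)I$ on this arc. By \eqref{scalar} and \eqref{pl2},
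\begin{equation}\label{lead}
\nu(z)^q\in\C^\times\, u_q(z)\otimes u_q'(z)\quad\text{for every $Z$-node }q.
\end{equation}

\begin{lemma}\label{LZ}
A component of the general member of a boundary curve has genus $h\leq4$. If $h\geq2$, it becomes reducible at some point of the boundary curve.
\end{lemma}
\begin{proof}
Let $h\geq2$. By Lemma \ref{diag}, the jacobians of this component trace out a closed curve in $\cA_h$ that is locally a diagonally embedded disc. After adding a level structure, its normalization is a quotient of that disc, and its Higgs field is strictly maximal. Since the curves are hyperelliptic, it carries a semistable family $f\colon X\to B$ of genus $h$; see \cite[\S1]{LZ}. Thus
$$
\deg f_*\omega_{X/B}=\tfrac h2\deg\Omega_B^1(\log\Delta_{nc}),
$$
where $\Delta_{nc}$ marks the fibres with non-compact jacobian.

Lu and Zuo \cite[Theorem 1.2]{LZ} proved that no such family exists for $h\geq5$. Tan's strict Arakelov inequality \cite{Tan,VZ} states that $\deg f_*\omega_{X/B}<\frac h2\deg\Omega^1_B(\log\Delta)$ for a non-isotrivial semistable family of genus $h\geq2$, where $\Delta$ marks all singular fibres. Hence $\Delta\neq\Delta_{nc}$.
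\end{proof}

\subsection*{Elliptic curves}
Let $\wp,\sigma,\sigma_j,e_j,g_2,g_3$ be the Weierstrass functions and constants of a lattice $\Lambda$. The normalized form of the second kind is $(\wp+G)dw$ for some $G$. Up to constants, the theta functions are $\exp(-Gw^2/2)$ times $\sigma$ or $\sigma_j$. Single out a half-period $\omega_1$, and put
$$
e=e_1,\qquad \delta=\tfrac12\wp''(\omega_1)=(e-e_2)(e-e_3)\neq0,\qquad\kappa=-G-e .
$$
Thus $\kappa=\vartheta''(0)/\vartheta(0)$ for the even theta function $\vartheta$ belonging to $\omega_1$, and $g_2=12e^2-4\delta$.

We scale periods so that the heat equation reads $\partial_\tau\vartheta=\frac12\partial_w^2\vartheta$. Comparing Taylor coefficients gives Ramanujan's equations
\begin{equation}\label{ram}
\dot G=\tfrac1{12}g_2-G^2,\qquad \dot g_2=6g_3-4Gg_2,\qquad \dot g_3=\tfrac13g_2^2-6Gg_3,
\end{equation}
and
\begin{equation}\label{ram2}
\dot\kappa=\kappa^2-\delta,\qquad \dot e=2\kappa e+\tfrac43\delta,\qquad\dot\delta=(4\kappa+6e)\delta .
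\end{equation}

\section{An Unbalanced Node}\label{sumsec}

\begin{proof}[Proof of Theorem \ref{sumthm}]
Let $B$ be the normalization of a component of the preimage in $\bar S$ of a general hyperplane section of the Satake compactification. It is a complete curve mapping to $S^\circ$, and it meets the boundary curves only at general points. It does meet them, because $\cH_g$ is affine. Let $X\to B$ be the minimal regular model of the family, and let $\Phi$ be the class of a fibre. Let $R_0,\dots,R_{2g+1}$ be the Weierstrass sections, which are disjoint.

Fix $i$. The $i$-th embedding of $F$ cuts out a plane in $H_1(J(C_s),\R)$. The component of the polarization on this plane is invariant under monodromy. It therefore defines a closed $2$-form on the total space of the jacobian fibration (a Betti form). This form has square zero, is invariant under $-1$, and vanishes on torsion sections. Let $\alpha\in H^2(X,\R)$ be its pullback under $x\mapsto x-R_0$.

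The class $\alpha$ is invariant under the hyperelliptic involution, and the quotient of $X$ is fibred in curves of genus zero. So $\alpha$ is a combination of $R_0$ and components of fibres.

For a node $q$ of a fibre of $X$, let $Y_q$ be the side that does not meet $R_0$. Let $h_q$ be its genus and put $m_q=m_i(Y_q)$. We have $Y_q^2=-1$ and $Y_q\cdot Y_{q'}=0$ for $q\neq q'$. Also $\alpha\cdot Y_q=m_q$ and $\alpha\cdot\Phi=1$. Hence
$$
\alpha=R_0+c\,\Phi-\sum_q m_qY_q
$$
for some $c$. From $\alpha\cdot R_0=0$ and $\alpha^2=0$ we get $c=-R_0^2=\sum m_q^2$. For $k\neq0$, the relation $\alpha\cdot R_k=0$ says that $c$ is the sum of the $m_q$ for which $Y_q$ meets $R_k$. Each $Y_q$ meets $2h_q+1$ of these $2g+1$ sections. Averaging over $k$ gives
$$
\sum_q m_q\Bigl(m_q-\frac{2h_q+1}{2g+1}\Bigr)=0 .
$$
If all nodes were balanced, every term would be negative, since $0<h_q<g$.
\end{proof}

\section{Components of Higher Genus}\label{highsec}

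We prove Theorem \ref{highthm}. By Lemma \ref{LZ} there are a point $s_0$, a branch $Z$ of the given boundary curve at $s_0$, and a node of $C_0$ that is not a $Z$-node. The plumbing parameter of this node vanishes on a curve through $s_0$. Let $Z'$ be a branch of that curve. We call the irreducible components of $C_0$ \emph{pieces}.

By Lemma \ref{diag}, $y=\tau I$ on $Z$ and $y=\tau'\ve$ on $Z'$. Here $\ve\in\cF$ is diagonal in the basis $(v_i)$, with eigenvalues $\ve_i$ of modulus $1$. It is not scalar, since the new node persists on $Z'$ but not on $Z$.

\begin{claim}\label{c1}
The $\ve_i$ are distinct.
\end{claim}
\begin{proof}
The algebra $D_Z\otimes\R$ consists of the operators that are real in the basis $(v_i)$. Likewise, $D_{Z'}\otimes\R$ consists of those that are real in the basis $(\ve_i^{1/2}v_i)$. Their intersection is a product of real matrix algebras, one for each distinct eigenvalue of $\ve$. The centre of $D_Z\cap D_{Z'}$ is a subfield of $F$, so the number of factors is $1$ or $g$.
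\end{proof}

\begin{claim}\label{c2}
Let $q$ be a $Z$-node. Then $\ve^q\in\C^\times u_q\otimes u_q'$, and at least one of the two pieces through $q$ is elliptic. The evaluation vectors at distinct $Z$-nodes on the same $Z$-component are orthogonal for the Hodge metric.
\end{claim}
\begin{proof}
By \eqref{scalar}, $\ve^q\neq0$. Now apply both parts of Lemma \ref{rank} along $Z'$, where $y^q=\tau'\ve^q$.

It follows that the block $\ve_{ac}$ between distinct non-adjacent $Z$-components vanishes. If $a,b,c$ are consecutive $Z$-components, the relation $\ve\bar\ve=I$ gives $\ve_{ab}\bar\ve_{bc}=0$. This is the asserted orthogonality.
\end{proof}

In particular no $Z$-node is a $Z'$-node. The situation is therefore symmetric, and each claim in this section also holds with $Z$ and $Z'$ interchanged.

\begin{claim}\label{c3}
For every $Z$-node $q$, the directions of $u_q(z)$ and $u_q'(z)$ are constant along $Z$. Every node of $C_0$ is a $Z$-node or a $Z'$-node.
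\end{claim}
\begin{proof}
The $Z$-components have genus at most $4$. By Claim \ref{c2}, one of genus $h$ has at most $h$ neighbours. Since $g\geq9$, there are at least three $Z$-components, and they do not consist of one central curve with elliptic tails. So there is a $Z$-node $q$ whose sides $Y,Y'$ both have genus at least $2$, and such that $Y$ contains at least two $Z$-components.

Let $A,A'$ be the diagonal blocks of $\ve$ for this node, and scale the evaluation vectors so that $\ve^q=u\otimes u'$. The vector $u$ is cyclic for $A$. Otherwise $A$ would have an eigenvector $x$ with $u^Tx=0$, and $x$ would be an eigenvector of $\ve$. By Claim \ref{c1} some $v_i$ would lie in $W_Y$, contrary to Lemma \ref{diag}. Similarly $u'$ is cyclic for $A'$. Therefore
$$
\mathbf u(\lambda)=\adj(\lambda-A)u\qquad\text{and}\qquad\mathbf u'(\lambda)=\adj(\lambda-A')u'
$$
parametrize rational normal curves in $\mathbb P(W_Y)$ and $\mathbb P(W_{Y'})$. They pass through $u$ and $u'$ at $\lambda=\infty$.

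The formula for the inverse of a block matrix gives
$$
\adj(\lambda-\ve)^q=\mathbf u(\lambda)\otimes\mathbf u'(\lambda).
$$
The coefficients of $\adj(\lambda-\ve)$ span $\C[\ve]=\cF$. So for each $x\in\cF$, the block $x^q$ is obtained by applying a linear functional on polynomials of degree at most $g-2$ to $\mathbf u(\lambda)\otimes\mathbf u'(\lambda)$. In other words, it is a Hankel matrix with at least two rows and two columns. Such a matrix has rank one only if the functional is a multiple of evaluation at a point of $\mathbb P^1$.

Apply this to $\nu(z)$, using \eqref{lead}. We find that $u_q(z)$ is proportional to $\mathbf u(\lambda(z))$ for some $\lambda(z)\in\mathbb P^1$. But $u_q(z)$ is supported on one $Z$-component, and this proper subspace of $W_Y$ contains only finitely many points of the rational normal curve. By continuity, $\lambda(z)=\infty$ near $s_0$. Then \eqref{scalar} shows that $I,\nu(z)$ span the same plane as $I,\ve$. The first assertion now follows from \eqref{lead}, for all $Z$-nodes.

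Any node that is not a $Z$-node gives a branch $Z''$ and a unitary matrix $\ve''$ in the same way, and $\ve''$ lies in the same plane. So $\ve''=a+b\ve$. The map $x\mapsto a+bx$ sends at least three points of the unit circle to the unit circle, whence $a=0$. By Lemma \ref{rank}(a), the node persists along $Z'$.
\end{proof}

We now use an orthonormal basis adapted to the pieces; it is no longer real. Let $L$ and $M$ be the matrices of the tensors $\sum v_i\otimes v_i$ and $\sum\ve_i\,v_i\otimes v_i$ in this basis. Both are symmetric and unitary. The matrix $L$ is block diagonal for the $Z$-components, and $M$ for the $Z'$-components.

\begin{claim}\label{c4}
Suppose that an elliptic piece $E$ carries a $Z$-node $q$ and a $Z'$-node $q'$. Then the other piece $X$ through $q'$ is elliptic, and $L_{EE}=0$.
\end{claim}
\begin{proof}
By Claims \ref{c2} and \ref{c3}, $E$ carries no other node. Move along $Z$. The plumbing parameter $t$ of $q'$ has the same order as $\tau$, by Lemma \ref{rank}(a).

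Let $\omega$ be a form supported on $X$. By Claim \ref{c3}, its continuation still vanishes at the branch of $q$ on $E$. Apply \eqref{pl1} to the node $q'$ of the $Z$-component containing $E$. It gives
$$
0=t\,a_1(\omega)B_1(q)+t^3a_3(\omega)B_3(q)+O(t^5).
$$
Taking $\omega$ with $a_1(\omega)\neq0$ at $s_0$, we get $B_1(q)=O(t^2)$.

Up to a unit, $B_1(q)$ is the invariant $\kappa$ of the deformed curve $E(s)$ for the half-period $q-q'$. By \eqref{ram2}, the zeros of $\kappa$ are simple. So the period of $E(s)$ is $O(t^2)$. This period equals $\tau L_{EE}+O(t^2)$, and hence $L_{EE}=0$.

Since $B_1(q)=0$ at $s_0$, the value of $B_3(q)$ there is a nonzero multiple of $\delta$. If $X$ had genus at least $2$, we could take $\omega$ with $a_1(\omega)=0\neq a_3(\omega)$ at $s_0$. The first term above would be $o(t^3)$, while the second has order exactly $t^3$. This is a contradiction.
\end{proof}

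By Claims \ref{c2} and \ref{c3}, an elliptic piece has either a single node, or one node of each kind. In the second case both its neighbours are elliptic, by Claim \ref{c4} and its symmetric version.

Suppose that some piece $X$ has genus at least $2$. Its neighbours are elliptic by Claim \ref{c2}, so they have no other nodes. Then $C_0$ is the union of the $Z$-component and the $Z'$-component containing $X$. This gives $g\leq4+4-2$, a contradiction.

So $C_0$ is a chain of $g$ elliptic curves, whose nodes are alternately $Z$-nodes and $Z'$-nodes. The blocks of $L$ and $M$ have size at most $2$. Each block of size $2$ is unitary and has a vanishing diagonal entry, by Claim \ref{c4}, so it is antidiagonal.

Therefore $M\bar L$ is a unitary monomial matrix. Its underlying permutation is the product of the two involutions given by alternate edges of a path, which is a $g$-cycle. All coordinates of a unit eigenvector of such a matrix have modulus $g^{-1/2}$. But $M\bar L$ is the operator sending $v_i$ to $\ve_iv_i$. Hence $m_i(Y)=h/g$ for every side $Y$ of genus $h$. \qed

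\section{Chains of Elliptic Curves}\label{chainsec}

We prove Theorem \ref{chainthm}. Let $s_0$ be a general point of the boundary curve $Z$. The components $E_a$ of $C_0$ are the vertices of a tree. Choose real unit vectors $f_a$ tangent to the $E_a$, and let $w_a$ be the dual coordinates.

\subsection*{Vanishing theta constants}
A theta characteristic of a nearby curve amounts to a characteristic on each $E_a$. The latter is either the odd one, or a partition of the four Weierstrass points of $E_a$ into two pairs. Let $a\neq c$ be non-adjacent vertices. Call a vertex between them \emph{paired} if its two nodes on the path from $a$ to $c$ form one of these pairs.

\begin{lemma}\label{theta}
Suppose that a characteristic is odd exactly at $a$ and $c$, and that the number of paired vertices between them is odd. Then its theta constant vanishes on all hyperelliptic deformations of $C_0$.
\end{lemma}
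\begin{proof}
Give signs to the $4g$ Weierstrass points of the components. The two branches of each node receive opposite signs. The signs are constant on $E_a$ and on $E_c$, and on every other component they separate the two pairs. This is possible because the graph is a tree. The hypothesis says that $E_a$ and $E_c$ get the same sign.

The points that are not nodes deform to the Weierstrass points of the smooth curve, and the signs split these into sets $T$ and $T'$. The theta characteristic of this partition has $h^0=\frac14\bigl||T|-|T'|\bigr|=2$; see \cite[IIIa, \S6]{Mum}.

Its limit on a component $E_b$ is found by collapsing each subtree attached to $E_b$ to its node. A subtree of genus $h$ counts as a point of $T$ exactly when the number of its points in $T$ is congruent to $h+1$ modulo $2$. By our choice of signs, this happens exactly when the node has the sign of $T$ on $E_b$. So the limit is the given characteristic.
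\end{proof}

Fix a general small value of $\tau$, and from now on write $y$ for $y-\tau I$. Let $\vartheta_b(w_b)$ be the theta functions of such a characteristic at the point $\tau$ of $Z$. Normalize them by $\vartheta_b(0)=1$ in the even case and $\vartheta_b'(0)=1$ in the odd case. By the heat equation, Lemma \ref{theta} becomes
\begin{equation}\label{gauss}
\Bigl[\exp\Bigl(\tfrac12\sum_{b,b'}y_{bb'}\partial_b\partial_{b'}\Bigr)\prod_b\vartheta_b(w_b)\Bigr]_{w=0}=0 .
\end{equation}
We call this \emph{the equation for $(a,c)$}.

Its left side is a sum over multigraphs, with loops allowed, which we call \emph{diagrams}. Suppose a diagram has $n_{bb'}$ edges from $b$ to $b'$, has $l$ loops in all, and has valence $d_b$ at $b$. It contributes
$$
2^{-l}\prod_{b\leq b'}\frac{y_{bb'}^{\,n_{bb'}}}{n_{bb'}!}\ \prod_b\vartheta_b^{(d_b)}(0).
$$
Only diagrams with odd valence exactly at $a$ and $c$ contribute. Each of them is the union of a path from $a$ to $c$ and some cycles.

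\subsection*{The tree is a chain}
Let $U\subset\cF$ consist of the matrices whose entries vanish at all pairs of distinct non-adjacent vertices. It is defined over $\Q$, and it contains a non-scalar element by \eqref{lead}. By \eqref{scalar}, an element of $U$ with a zero entry at some edge is scalar. So $U$ is spanned by $I$ and an element $\nu\in F$, all of whose edge entries are nonzero. We have $\cF=\C[\nu]$.

Write $y=\sum_{k<g}c_k\nu^k$. Restrict to an arc on which $c_0=0$; it is not contained in $Z$. Put $t=c_1$. The leading coefficient of $y$ lies in $U$, so $y=tν+o(t)$. All estimates below refer to orders of vanishing on this arc.

The equation for $(a,c)$ expresses $y_{ac}$ as a sum of diagrams with at least two edges. Induction on the order then gives
\begin{equation}\label{dist}
y_{ac}=O\bigl(t^{\operatorname{dist}(a,c)}\bigr).
\end{equation}
For consecutive vertices $a,b,c$ it gives $y_{ac}=-\kappa_b\,y_{ab}y_{bc}+O(t^3)$. Here $\kappa_b$ belongs to the half-period separating the two nodes on $E_b$. For consecutive $a,b,c,d$, the $(a,d)$ entry of $y\nu=\nu y$ gives $y_{ac}\nu_{cd}=\nu_{ab}y_{bd}+O(t^3)$. Hence $\kappa_b=\kappa_c$.

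Different half-periods on $E_b$ have different values of $\kappa$. So a vertex of valence at least $3$ can have only leaves as neighbours, which would force $g\leq5$. The tree is therefore a chain $1,\dots,g$.

All interior vertices have the same function $\kappa(\tau)$. By \eqref{ram2} they have the same $e$ and $\delta$, hence the same lattice $\Lambda$ and half-period $\omega_1$. Put $\rho_a=\nu_{a,a+1}$ and $\beta_a=\nu_{aa}$. Changing the signs of the $f_a$, we assume $\rho_a>0$.

\subsection*{The interior of the chain}
Equation \eqref{gauss} is unchanged, up to a unit, if we replace every $\vartheta_b$ by $\exp(-\kappa w^2/2)\vartheta_b$ and $y$ by $y(1-\kappa y)^{-1}\in\cF$. We make this change, and define $c_k$, the arc and $t$ anew. By \eqref{dist}, $c_k=O(t^k)$.

At an interior vertex we now have three kinds of functions. The paired function and the odd function are
$$
\varphi=\exp(ew^2/2)\,\sigma_1=1-\tfrac{\delta}{12}w^4-\tfrac{e\delta}{30}w^6+\cdots,\qquad\psi=\exp(ew^2/2)\,\sigma .
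$$
An unpaired even function is $\chi=\exp(ew^2/2)\,\sigma_2$. We have
\begin{equation}\label{taylor}
\varphi''(0)=0,\quad\varphi^{(4)}(0)=-2\delta,\quad\psi'''(0)=3e,\quad\chi^{(4)}(0)-3e\,\chi''(0)=\delta .
\end{equation}
For the last identity, use $\chi''(0)=e-e_2$ and $\chi^{(4)}(0)=3(e-e_2)^2-2(e_2-e)(e_2-e_3)$. Note that a vertex carrying $\varphi$ has valence $0$ or at least $4$ in every contributing diagram.

For consecutive $a,b,c$ the equation is now
$$
y_{ac}=\delta\, y_{ab}y_{bc}y_{bb}+O(t^4).
$$
So entries at distance $2$ are $O(t^3)$. The equations at distance $3$ then give $c_k=O(t^4)$ for $k\geq3$. Therefore $c_2=\delta\beta_bt^3+O(t^4)$ for every interior $b$, and all interior $\beta_b$ are equal. Subtracting a scalar from $\nu$, and choosing the arc again, we make them zero.

Then $c_2=O(t^4)$, and $y_{bb}=O(t^4)$ for interior $b$. In the equation for a pair at distance at least $3$, every diagram other than the single edge is now $O(t^5)$. Indeed, it either contains an edge of length at least $2$ and another edge, or has valence at least $4$ at a paired vertex. So $c_k=O(t^5)$ for $k\geq3$.

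Accordingly, assign \emph{costs} as follows. An edge costs $1$, $4$ or $5$ if its length is $1$, $2$ or at least $3$. A loop costs $4$ at an interior vertex and $1$ at an end. A diagram of total cost $k$ is $O(t^k)$.

\begin{claim}\label{c5}
We have $c_k=O(t^8)$ for $k\geq4$.
\end{claim}
\begin{proof}
Otherwise, among the $c_k$ with $k\geq4$ of smallest order, take the one with largest $k$. Consider the equation for $(1,k+1)$ with exactly three paired vertices. The single edge has the same order as $c_k$. Any other diagram containing an edge of length at least $4$ has larger order.

In a remaining diagram, the path from $1$ to $k+1$ costs at least $k$, plus $2$ for each edge of length $2$ or $3$. Each paired vertex is either jumped over by such an edge, or lies on a cycle. One such edge jumps over at most two vertices. A cycle through an interior vertex costs at least $2$, and it costs at least $4$ if it meets three vertices. So the diagram costs at least $k+4\geq8$, a contradiction.
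\end{proof}

For the odd function $\psi_a$ at a vertex $a$, let $\mu_a(x)$ be the ratio of the third to the first derivative of $\exp(\frac12x\partial_w^2)\psi_a$ at $w=0$. This function accounts for the loops at $a$. For interior $a$ we have $\mu_a(0)=3e$. For consecutive $a,b,c$ we get
\begin{equation}\label{two}
y_{ac}=\tfrac\delta3\bigl(\mu_a(y_{aa})\,y_{ab}^3y_{bc}+\mu_c(y_{cc})\,y_{ab}y_{bc}^3\bigr)+O(t^6).
\end{equation}
For consecutive $a,b,c,d$, put $\varphi$ at $b$ and $\chi$ at $c$. The equation for $(a,d)$ is
$$
y_{ad}+\chi''(0)\,y_{ac}y_{cd}-\tfrac\delta3\bigl(\mu_a(0)\chi''(0)\,y_{ab}^3y_{bc}+\chi^{(4)}(0)\,y_{ab}y_{bc}^3\bigr)y_{cd}=O(t^6).
$$
Substituting \eqref{two} and using \eqref{taylor}, we find $y_{ad}=\frac13\delta^2y_{ab}y_{bc}^3y_{cd}+O(t^6)$. Thus
$$
c_3=\tfrac13\delta^2\rho_b^2\,t^5+O(t^6)\qquad(2\leq b\leq g-2).
$$
So these $\rho_b$ are equal. We scale $\nu$ to make them $1$, which proves (i). Equation \eqref{two} for $(3,5)$ now gives $c_2=2e\delta t^4+O(t^6)$.

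\subsection*{The ends of the chain}
By symmetry it suffices to treat the first end. Put $\rho=\rho_1$, $\beta=\beta_1$ and $r=\rho^{-2}$. We have $y_{13}=\rho(c_2+c_3\beta)+O(t^8)$. The terms in $t^4$ and $t^5$ of \eqref{two} for $(1,3)$ give
\begin{equation}\label{end}
\mu_1(0)=3re,\qquad \beta\bigl(\delta-\rho^2\mu_1'(0)\bigr)=0 .
\end{equation}

The first relation says that the invariant $G$ of $E_1$ equals $-\kappa-re$, as a function of $\tau$. Insert this in the first two equations \eqref{ram} and use \eqref{ram2}. The invariants of $E_1$ come out as
$$
g_2=12r^2e^2+(12-16r)\delta,\qquad g_3=-8r^3e^3+(16r^2-24r+12)e\delta .
$$
The third equation becomes
$$
8(1-r)(1-2r)\,\delta\,(9e^2-8\delta)=0 .
$$
Since $e^2/\delta$ is not constant along $Z$, we get $r=1$ or $r=\frac12$. If $r=1$, then $E_1$ has the lattice $\Lambda$. This proves (iii).

The function $-\frac13\mu_1(x)$ is the $G$-component of the solution of \eqref{ram} with initial values $G=-re$ and the above $g_2,g_3$. So $\mu_1'(0)=(4r-3)\delta$. If $r=\frac12$, then \eqref{end} gives $\beta=0$.

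It remains to show that $\beta^3=\beta$ when $r=1$. We use the equations for $(3,5)$, $(3,6)$ and $(1,3)$ modulo $t^8$. In each of them we put $\varphi$ at all interior vertices outside the interval $[a,c]$.

\begin{claim}\label{c6}
After division by a unit, each of these equations involves, modulo $t^8$, only diagrams supported on its interval.
\end{claim}
\begin{proof}
Let $b=a+1$ be the paired vertex. Suppose that a diagram meets an interior vertex $v$ outside the interval. The edges at $v$ cost at least $4$. Likewise, either the edges at $b$ cost at least $4$, or a single edge of cost at least $4$ jumps over $b$.

If these two groups of edges are disjoint, the total cost is at least $8$. If they share an edge joining $v$ to $b$, that edge costs at least $4$, and the other edges at $v$ and $b$ cost at least $4$. If they share an edge from $v$ jumping over $b$, it costs $5$, and the other edges at $v$ cost at least $3$.

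Finally, an end of the chain outside the interval can be joined to it, avoiding such vertices $v$, only by two edges of length at least $2$. The loops at such ends contribute a unit factor.
\end{proof}

By Claim \ref{c5}, $y\equiv t\nu+c_2\nu^2+c_3\nu^3$ modulo $t^8$. The equations for $(3,5)$ and $(3,6)$ determine $c_2$ and $c_3$ modulo $t^8$, by iteration. They are polynomials in $t$ whose coefficients are homogeneous polynomials in $e_1,e_2$. Hence the coefficient of $t^7$ in the equation for $(1,3)$ is also a homogeneous polynomial in $e_1,e_2$. It vanishes along $Z$, where $e_1/e_2$ is not constant, so it vanishes identically. We may therefore compute it at $e=0$.

For $e=0$ we have
$$
\varphi=1-\tfrac\delta{12}w^4+O(w^8),\qquad\psi=w+\tfrac\delta{60}w^5+O(w^9),\qquad\chi^{(4)}(0)=\delta .
$$
All the $\mu_a$ that occur equal $\mu(x)=\delta x-\delta^2x^3+O(x^5)$, by \eqref{ram}. Modulo $t^8$, the equation for consecutive $a,b,c$ is
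\begin{equation}\label{seven}
y_{ac}\equiv\delta\,y_{ab}y_{bc}y_{bb}+\tfrac\delta3\bigl(\mu(y_{aa})\,y_{ab}^3y_{bc}+\mu(y_{cc})\,y_{ab}y_{bc}^3\bigr).
\end{equation}
For $(3,5)$ it gives $c_2\equiv0$. Since $\psi'''(0)=\varphi''(0)=\varphi^{(6)}(0)=0$, the equation for $(3,6)$ reduces to $y_{36}\equiv\frac13\delta^2y_{34}y_{45}^3y_{56}$. So $c_3\equiv\frac13\delta^2t^5$.

At the end of the chain we have $y_{13}\equiv y_{22}\equiv c_3\beta$ and $y_{33}\equiv0$. Also $y_{11}=\beta t+O(t^5)$, and $y_{12},y_{23}$ are $t+O(t^5)$. So \eqref{seven} for $(1,3)$ reads
$$
c_3\beta\equiv\delta t^2c_3\beta+\tfrac\delta3t^4\bigl(\delta\beta t-\delta^2\beta^3t^3\bigr).
$$
The terms in $t^5$ cancel, and those in $t^7$ give $\frac13\delta^3(\beta-\beta^3)=0$. Hence $\beta\in\{0,1,-1\}$, and (ii) follows. \qed

\section{Mestre's Examples}\label{mestre}

We check that the chain found in Section \ref{mainsec} lies in the boundary of $M_p$.

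Let $E=\C^\times/\mathsf q^{\Z}$ and $E'=\C^\times/\mathsf q^{p\Z}$, with the natural isogeny $E'\to E$. Let $D\to E$ be the double cover $y^2=x-T$, and let $D'$ be its pullback to $E'$. The curve $D'$ has an automorphism $\theta$ of order $p$, lifting the translation by $\mathsf q$. It also has an involution $\iota$ that lifts $z\mapsto z^{-1}$ and fixes $y$. Mestre's curve is $D'/\iota$, and its real multiplication is generated by $\theta+\theta^{-1}$.

Take $T=x(\mathsf q^{1/2}\xi)$, put $z=\mathsf q^{1/2}w$, and let $\mathsf q\to0$. After rescaling $y$, the curve $D$ tends to the elliptic curve
$$
E_\xi\colon\ y^2=w+w^{-1}-\xi-\xi^{-1},
$$
with its branch points $w=0$ and $w=\infty$ identified. As $\xi$ varies, this gives every elliptic curve with a point of order $2$.

The curve $D'$ tends to a cycle of $p$ copies of $E_\xi$, rotated by $\theta$. The involution $\iota$ reflects the cycle, fixing one node and one component. It acts on that component by $w\mapsto w^{-1}$, with rational quotient. So the stable limit of $D'/\iota$ is a chain of $g$ copies of $E_\xi$, glued at $w=0$ and $w=\infty$.

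Let $\omega_0$ be a nonzero regular form on the fixed component, and let $\omega_k$, for $k\in\Z/p\Z$, be its translates. Then $\iota^*\omega_k=-\omega_{-k}$. The forms $\omega_k-\omega_{-k}$, for $1\leq k\leq g$, are a basis of the regular forms on the chain. In this basis $\theta+\theta^{-1}$ is tridiagonal, with all off-diagonal entries equal to $1$ and with diagonal $(0,\dots,0,-1)$. This is the matrix $\nu$ of Section \ref{mainsec}.

\end{document}
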